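\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Mat}{\mathbb M}
\newcommand{\Ms}{\mathbb M^{3\times3}_{\mathrm{sym}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\Rc}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wsto}{\stackrel{*}{\rightharpoonup}}
\newcommand{\dpr}[1]{\langle #1\rangle}
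\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Michael--Simon inequality and Michell trusses]{Light structures of small content: the anisotropic Michael--Simon inequality and Michell trusses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lower bounds in the theory of light structures rest on the fact that an equilibrated stress carried by a set of vanishing volume behaves as if it took values in the singular matrices. We show that the singular matrices can be replaced by the matrices of rank less than $m$ when the carrying set has small $m$-dimensional Hausdorff content. This has two consequences. First, the Michael--Simon inequality holds, in any dimension and codimension, for every anisotropic integrand satisfying the atomic condition. In fact, the first half of that condition is necessary and sufficient for a version of the inequality for general varifolds. Second, for any Hooke's law in three dimensions, the minimum-compliance problem among shapes of volume $\e$ and perimeter at most $p_\e$ converges to Michell's truss problem whenever $\sqrt\e\ll p_\e\ll1$.
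\end{abstract}

\maketitle

\section{Introduction}

The Michael--Simon inequality~\cite{MS,All72} bounds the area of a surface in terms of its first variation, with a constant that does not depend on the surface. Its classical proofs use the monotonicity formula, which is not available for anisotropic energies~\cite{All74}. It is a long-standing question whether the inequality nevertheless holds for such energies. The natural ellipticity assumption is the atomic condition of De~Philippis, De~Rosa and Ghiraldin~\cite{DDG}, which characterizes the integrands for which Allard's rectifiability theorem is true.

For surfaces in $\R^3$, De~Philippis and Pigati~\cite{DP}, building on unpublished work of Almgren, proved the inequality for convex integrands close to the area and for a class containing the $\ell^p$-norms. They also showed that, under the atomic condition, it is equivalent to a compactness property of rectifiable varifolds. Gennaioli and Rindler~\cite{GR} report that their solution of the Vanishing Mass Conjecture has recently been applied to the inequality as well (reference [FT26] there). We have not seen that work, and it may overlap with Theorem~\ref{thm:MS} below.

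Here we prove the inequality under the atomic condition alone, in every dimension and codimension. The idea comes from shape optimization, and the proof also yields a derivation of spatial Michell trusses from elasticity.

We now fix the setting. Let $2\le m<n$, let $G(n,m)$ be the Grassmannian, whose elements we identify with orthogonal projections, and let $\Psi\colon G(n,m)\to(0,\infty)$ be of class $\mathrm C^1$. An $m$-varifold is a nonnegative Radon measure $V$ on $\R^n\times G(n,m)$, and $\|V\|$ denotes its projection to $\R^n$. The first variation of the energy $\int\Psi(T)\dd V(x,T)$ is
\[
\delta_\Psi V(g)=\int\dpr{B_\Psi(T),\nabla g(x)}\dd V(x,T),\qquad g\in \mathrm C^1_c(\R^n;\R^n),
\]
where the matrix $B_\Psi(T)$ is defined by
\begin{equation}\label{eq:B}
\dpr{B_\Psi(T),X}=\Psi(T)\dpr{T,X}+\mathrm d\Psi(T)\bigl[T^\perp XT+(T^\perp XT)^{\mathsf T}\bigr],\qquad X\in\Mat^{n\times n},
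\end{equation}
see~\cite{DDG}. The \emph{atomic condition} requires that, for every probability measure $\pi$ on $G(n,m)$,
\begin{itemize}[leftmargin=16mm]
\item[(AC1)] the matrix $\int B_\Psi\dd\pi$ has rank at least $m$;
\item[(AC2)] if this rank equals $m$, then $\pi$ is a Dirac mass.
\end{itemize}
We measure the size of a set $S\subset\R^n$ by its Hausdorff content
\[
\HH^m_\infty(S):=\inf\Bigl\{\sum_i(\diam E_i)^m \ :\ S\subset\bigcup_{i=1}^\infty E_i\Bigr\}.
\]
Our first main result is the following.

\begin{thm}\label{thm:MS}\phantom{.}
\begin{enumerate}[(i)]
\item {\bf General varifolds.} Condition \textup{(AC1)} holds if and only if there is $C>0$ such that
\begin{equation}\label{eq:MS1}
\|V\|(\R^n)\le C\,\HH^m_\infty(S)^{1/m}\,|\delta_\Psi V|(\R^n)
\end{equation}
whenever $\|V\|$ and $\delta_\Psi V$ are finite measures and $\|V\|$ is concentrated on a Borel set $S$ with $\HH^m_\infty(S)<\infty$.
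\item {\bf Michael--Simon inequality.} Assume \textup{(AC1)}. There is $C=C(n,m,\Psi)$ such that
\begin{equation}\label{eq:MS2}
\biggl(\int\phi^{\frac m{m-1}}\dd\|V\|\biggr)^{\frac{m-1}m}\le C\int|T\nabla\phi|\dd V+C\int\phi\dd|\delta_\Psi V|
\end{equation}
for every nonnegative $\phi\in\mathrm C^1_c(\R^n)$ and every rectifiable $m$-varifold $V$ with multiplicity at least $1$ for which $\delta_\Psi V$ is a Radon measure.
\item {\bf Closure.} Assume \textup{(AC1)} and \textup{(AC2)}. Let $V_k\wsto V$, where the $V_k$ are as in \textup{(ii)} and the measures $|\delta_\Psi V_k|$ are locally uniformly bounded. Then $V$ is rectifiable, with multiplicity at least $c(n,m,\Psi)>0$.
\end{enumerate}
\end{thm}

Condition (AC1) holds for all convex integrands in codimension one, and for all integrands $\mathrm C^1$-close to the area in any codimension; see Remark~\ref{rem:examples}.

Our second result concerns the stiffest elastic structure of small volume $\e$. Its limit as $\e\downarrow0$ was conjectured by Bouchitt\'e~\cite{Bou} and identified in~\cite{BIR} for the Frobenius energy. Andreakis, Iurlano and Rindler~\cite{AIR} extended this to all Hooke's laws. In the plane the limit is Michell's truss problem~\cite{Mic}. In space it is not, because thin sheets can be more efficient than bars. Computations indicate that trusses come back when sheets are excluded by geometric constraints~\cite{SAA}, but we know of no derivation of the spatial Michell problem from three-dimensional shape optimization. We show that a bound on the perimeter suffices.

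Let $\Omega\subset\R^3$ be bounded, open and convex. Let $\Cbb$ be a symmetric positive definite linear map on $\Ms$, and put $j^*(\tau):=\frac12\dpr{\Cbb^{-1}\tau,\tau}$. Let $f=\sum_iF_i\delta_{x_i}\neq0$ be a finite system of forces with $x_i\in\Omega$. We assume that $f$ is \emph{balanced}, that is, it vanishes on all infinitesimal rigid motions. Point forces have infinite compliance, so we spread them over the thickness of a bar:
\[
f_\e:=\sum_iF_i\,\frac{\mathbf 1_{B(x_i,\sqrt\e)}}{\LL^3(B(x_i,\sqrt\e))}.
\]
Given $p_\e>0$, the admissible shapes and their rescaled compliance are
\begin{align*}
\A_\e&:=\bigl\{\omega\subset\Omega\text{ measurable}\ :\ \LL^3(\omega)=\e,\ \operatorname{Per}(\omega;\R^3)\le p_\e\bigr\},\\
\mathscr C_\e(\omega)&:=\inf\Bigl\{\e\int_{\R^3} j^*(\lambda)\dd x\ :\ \lambda\in\mathrm L^2(\R^3;\Ms),\ \lambda=0\text{ outside }\omega,\ -\dive\lambda=f_\e\Bigr\}.
\end{align*}
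For a unit vector $v$ let $Y(v):=1/(2j^*(v\otimes v))$ be the Young modulus in direction $v$, and define two norms on $\Ms$ by
\[
\rho(\xi):=\max_{|v|=1}\sqrt{Y(v)}\,|\xi v\cdot v|,\qquad\rho^\circ(\tau):=\max_{\rho(\xi)\le1}\dpr{\xi,\tau}.
\]
\emph{Michell's problem} is
\begin{equation}\label{eq:Michell}
\kappa:=\min\biggl\{\int\rho^\circ\Bigl(\frac{\mathrm d\lambda}{\mathrm d|\lambda|}\Bigr)\dd|\lambda|\ :\ \lambda\in\M(\overline\Omega;\Ms),\ -\dive\lambda=f\text{ in }\R^3\biggr\}.
\end{equation}
For an isotropic material $Y$ is constant, and $\rho^\circ(\tau)=Y^{-1/2}(|\tau_1|+|\tau_2|+|\tau_3|)$ is Michell's classical integrand, the $\tau_i$ being the eigenvalues of $\tau$.

\begin{thm}\label{thm:Michell}
Assume that $p_\e\to0$ and $p_\e/\sqrt\e\to\infty$ as $\e\downarrow0$.
\begin{enumerate}[(i)]
\item {\bf Minimum values.} We have $\lim_{\e\downarrow0}\inf_{\A_\e}\mathscr C_\e=\kappa^2/2$.
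\item {\bf Almost-minimizers.} Let $\e_k\downarrow0$ and $\omega_k\in\A_{\e_k}$ satisfy $\mathscr C_{\e_k}(\omega_k)\to\kappa^2/2$. Then there is a solution $\lambda$ of~\eqref{eq:Michell} such that, along a subsequence,
\[
\frac{\LL^3\res\omega_k}{\e_k}\wsto\frac1\kappa\,\rho^\circ\Bigl(\frac{\mathrm d\lambda}{\mathrm d|\lambda|}\Bigr)|\lambda|.
\]
\end{enumerate}
\end{thm}

A bar of unit length and volume $\e$ has perimeter of order $\sqrt\e$, whereas a sheet has perimeter of order $1$. So the theorem covers the whole range between these two scales.

Both theorems grow out of the lower bound in~\cite{AIR}, which in turn develops~\cite{BIR}. There the limit integrand is never computed. One conjugates $j^*$ over the cone of singular matrices only, and notes that for $\xi$ in the resulting unit ball the form $Q_\xi(\tau)=j^*(\tau)-\frac12\dpr{\xi,\tau}^2$ is nonnegative on that cone. Compensated compactness then shows that $Q_\xi$ has a sign on stresses carried by sets of vanishing volume. We follow this scheme with the smaller cones
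\[
\Lambda_m:=\{\tau\in\Mat^{n\times n}\ :\ \rank\tau<m\}.
\]
Tartar's theorem on quadratic forms does not apply to them. We therefore pass from $Q_\xi$ to its convex factor $\sqrt{2j^*}-\dpr{\xi,\cdot}$ and prove the following substitute.

\begin{thm}\label{thm:content}
Let $2\le m\le n$, let $\K\subset\Mat^{n\times n}$ be a closed convex cone, and let $q\colon\Mat^{n\times n}\to\R$ be convex and positively $1$-homogeneous with $q\ge0$ on $\K\cap\Lambda_m$. For every $\alpha>0$ there is $C>0$ with the following property. Let $\lambda\in\M(\R^n;\Mat^{n\times n})$ be such that $\frac{\mathrm d\lambda}{\mathrm d|\lambda|}\in\K$ holds $|\lambda|$-a.e.\ and $\dive\lambda$ is a finite measure. If $\lambda$ is concentrated on a Borel set $S$ with $\HH^m_\infty(S)<\infty$, then
\begin{equation}\label{eq:content}
\int q\Bigl(\frac{\mathrm d\lambda}{\mathrm d|\lambda|}\Bigr)\dd|\lambda|\ \ge\ -\alpha\,|\lambda|(\R^n)-C\,\HH^m_\infty(S)^{1/m}\,|{\dive\lambda}|(\R^n).
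\end{equation}
\end{thm}

For $m=n$ this is a variant of the vanishing mass theorem of~\cite{GR}, proved there by the heat flow. For $\HH^m_\infty(S)=0$ it follows from the dimension estimates of~\cite{ADHR}. The new point is that it holds uniformly for $m<n$ and sets of small positive content. Projecting onto $m$-planes does not reduce this case to $m=n$, since distant parts of $\lambda$ can overlap and cancel in the projection. We first locate, by a stopping time on the $m$-dimensional density, cubes in which the averaged direction of $\lambda$ is almost constant, and we project only inside those cubes.

Our constants come from a compactness argument and are not explicit. We do not decide whether (AC1) is necessary for~\eqref{eq:MS2}, and we do not treat the borderline regimes $p_\e\sim1$ and $p_\e\sim\sqrt\e$.

\section{Preliminaries}

\subsection{Notation}
Matrices carry the Frobenius product $\dpr{\cdot,\cdot}$ and norm $|\cdot|$. The divergence acts on rows and is taken in the sense of distributions on the whole space. We write $\M(X;Z)$ for the finite $Z$-valued Radon measures supported in $X$, and $P_\#$ for the push-forward under a map $P$. If $q$ is positively $1$-homogeneous, then $q[\lambda]$ denotes the measure $q(\frac{\mathrm d\lambda}{\mathrm d|\lambda|})|\lambda|$. A \emph{cube} is a set $Q=x+[0,\ell)^n$, and $\ell(Q):=\ell$. The constants $c,C>0$ may change from line to line.

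We need the boxing inequality of Gustin~\cite{Gus}, whose short proof we recall.

\begin{lem}\label{lem:boxing}
Let $\omega\subset\R^3$ be a bounded set of finite perimeter and let $\omega^{(1)}$ be its set of points of density $1$. Then $\HH^2_\infty(\omega^{(1)})\le C\operatorname{Per}(\omega;\R^3)$.
\end{lem}

\begin{proof}
Every $x\in\omega^{(1)}$ is the center of a ball $B(x,r_x)$ of which $\omega$ fills exactly one half, and these radii are bounded. The relative isoperimetric inequality gives $r_x^2\le C\operatorname{Per}(\omega;B(x,r_x))$. It remains to sum over a disjoint subfamily whose fivefold dilates cover $\omega^{(1)}$.
\end{proof}

\subsection{Convex analysis}
For $\tau\in\Mat^{3\times3}$ with symmetric part $\tau^{\rm sym}$, and for $\xi\in\Ms$, we set
\[
N(\tau):=\sqrt{2j^*(\tau^{\rm sym})},\qquad q_\xi(\tau):=N(\tau)-\dpr{\xi,\tau}.
\]
Both functions are convex and positively $1$-homogeneous. On $\Ms$, the function $N$ is a norm and $2Q_\xi=q_\xi q_{-\xi}$. The next lemma is the analogue for $\Lambda_2$ of the convex analysis in~\cite[Section~2]{AIR}.

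\begin{lem}\label{lem:qxi}
For every $\xi\in\Ms$,
\[
\sup_{\tau\in\Ms\cap\Lambda_2}\bigl\{\dpr{\xi,\tau}-j^*(\tau)\bigr\}=\tfrac12\rho(\xi)^2 .
\]
If $\rho(\xi)\le1$, then $q_\xi\ge0$ on $\Ms\cap\Lambda_2$.
\end{lem}

\begin{proof}
The elements of $\Ms\cap\Lambda_2$ are the matrices $\tau=t\,v\otimes v$ with $t\in\R$ and $|v|=1$. For these, $j^*(\tau)=t^2/(2Y(v))$ and $\dpr{\xi,\tau}=t\,\xi v\cdot v$. Maximizing over $t$ and $v$ gives the first claim. The second follows from $q_\xi(\tau)=|t|Y(v)^{-1/2}-t\,\xi v\cdot v$.
\end{proof}

\subsection{Singular integrals}
Let $\Phi$ be the fundamental solution of the Laplacian in $\R^m$, $m\geq2$. For $H\in\mathrm C_c^\infty(\R^m;\Mat^{m\times m})$ put $\T H:=\Phi*\dive\dive H$. The entries of $\T$ are second-order Riesz transforms, so by the Calder\'on--Zygmund theorem~\cite[Chapters~II and~III]{Ste},
\begin{equation}\label{eq:weak}
\LL^m(\{|\T H|>s\})\le Cs^{-1}\|H\|_{\mathrm L^1},\qquad s>0.
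\end{equation}

\begin{lem}\label{lem:CZ}
Let $H_k=h_k+\sum_ib_{k,i}$ be finite sums of smooth matrix fields, all supported in a fixed ball of $\R^m$. Assume that $b_{k,i}$ has integral zero and is supported in a ball $B(y_{k,i},r_{k,i})$, and that
\[
\|h_k\|_{\mathrm L^1}\to0,\qquad\sup_k\sum_i\|b_{k,i}\|_{\mathrm L^1}<\infty,\qquad\sum_ir_{k,i}^m\to0 .
\]
Then $\T H_k\to0$ in measure and in the sense of distributions.
\end{lem}

\begin{proof}
By~\eqref{eq:weak}, $\T h_k\to0$ in measure. Choose $t_k\ge2$ with $t_k\to\infty$ and $t_k^m\sum_ir_{k,i}^m\to0$. Since $b_{k,i}$ has integral zero,
\[
|\T b_{k,i}(y)|\le C\,r_{k,i}\,\|b_{k,i}\|_{\mathrm L^1}\,|y-y_{k,i}|^{-m-1}\qquad\text{if }|y-y_{k,i}|\ge2r_{k,i}.
\]
Hence $\sum_i\T b_{k,i}$ has $\mathrm L^1$-norm at most $C/t_k$ outside $\bigcup_iB(y_{k,i},t_kr_{k,i})$. The measure of this union tends to zero, which proves convergence in measure.

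For a test function $\psi$, the field $\nabla^2(\Phi*\psi)$ is bounded and Lipschitz on bounded sets. Therefore
\[
\Bigl|\int\psi\,\T H_k\dd y\Bigr|=\Bigl|\int\dpr{\nabla^2(\Phi*\psi),H_k}\dd y\Bigr|\le C\|h_k\|_{\mathrm L^1}+C\max_ir_{k,i}\to0.\qedhere
\]
\end{proof}

\section{Lower bound}\label{sc:lower}

In this section we prove Theorem~\ref{thm:content} and deduce the lower bound for the compliance. Let $m,\K,q$ be as in that theorem. We call $\lambda\in\M(\R^n;\Mat^{n\times n})$ \emph{admissible} if $\dive\lambda$ is a finite measure and $\frac{\mathrm d\lambda}{\mathrm d|\lambda|}\in\K$ almost everywhere. For such $\lambda$, and for cubes $Q$ with $|\lambda|(Q)>0$, we write
\[
\mu:=|\lambda|,\qquad\sigma:=\frac{\mathrm d\lambda}{\mathrm d\mu},\qquad\sigma_Q:=\frac{\lambda(Q)}{\mu(Q)}.
\]
Note that $\sigma_Q\in\K$ and $|\sigma_Q|\le1$. Given a number $M\ge8$, we denote by $Q^\circ$ the closed cube with the same center as $Q$ and side length $(1-2/M)\ell(Q)$.

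\subsection{A local estimate}
The next lemma combines a projection with the weak-type estimate, in the manner of Allard's strong constancy lemma~\cite{All86} and of~\cite{DR,DDG,ADHR}. In contrast to those arguments, $\sigma$ itself need not be close to a constant. This is required only of its averages over small cubes.

\begin{lem}\label{lem:local}
For all $\alpha>0$ and $M\ge8$ there is $\eta\in(0,1)$ with the following property. Let $\lambda$ be admissible, let $Q$ be a cube with $\mu(Q)>0$, and let $\Rc$ be a family of disjoint subcubes of $Q$ of positive $\mu$-measure. Assume that
\begin{enumerate}[(a)]
\item $\mu(Q^\circ)\ge M^{-m}\mu(Q)$,
\item $\sum_{R\in\Rc}\ell(R)^m\le\eta\,\ell(Q)^m$,
\item $\ell(Q)\,|{\dive\lambda}|(Q)\le\mu(Q)$,
\item $\mu\bigl(Q\setminus\bigcup\Rc\bigr)+\sum_{R\in\Rc}|\sigma_R-\sigma_Q|\,\mu(R)\le\eta\,\mu(Q)$.
\end{enumerate}
Then $q(\sigma_Q)\ge-\alpha$.
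\end{lem}

\begin{proof}
Suppose not. Then for each $k\geq2$ there is a counterexample $\lambda_k=\sigma_k\mu_k$, $\Rc_k$ with $\eta=1/k$. After rescaling, $Q=[0,1)^n$ and $\mu_k(Q)=1$. Along a subsequence $(\sigma_k)_Q\to A\in\K$, and $q(A)\le-\alpha$. Hence $\rank A\ge m$, so there are $P,P'\in\Mat^{m\times n}$ with
\[
P'AP^{\mathsf T}=I_m .
\]
By discarding cubes of total mass at most $1/k$, we may assume that $\Rc_k$ is finite. We still have
\begin{equation}\label{eq:small}
\sum_{R\in\Rc_k}\ell(R)^m+\mu_k\Bigl(Q\setminus\bigcup\Rc_k\Bigr)+\sum_{R\in\Rc_k}|(\sigma_k)_R-A|\,\mu_k(R)\to0 .
\end{equation}

\emph{Step 1: Projection.} Fix a smooth $\varphi$ with compact support in the interior of $Q$ such that $0\le\varphi\le1$ and $\varphi=1$ on $Q^\circ$. Let $\zeta_k$ be a standard mollifier on $\R^m$ of radius $\min_{R\in\Rc_k}\ell(R)$. Define
\begin{align*}
\gamma_k&:=\zeta_k*P_\#(\varphi\mu_k),\\
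g_k&:=\zeta_k*P_\#\bigl(P'\dive(\varphi\lambda_k)\bigr),\\
H_k&:=\zeta_k*P_\#\bigl(\varphi\,P'(A-\sigma_k)P^{\mathsf T}\mu_k\bigr).
\end{align*}
These functions are smooth and supported in a fixed ball. By (a) we have $\int\gamma_k\dd y\ge M^{-m}$, and by (c) the $g_k$ are bounded in $\mathrm L^1$. For $\psi\in\mathrm C^\infty(\R^m;\R^m)$, the chain rule gives
\[
\int\varphi\,\dpr{\nabla\psi(Px),P'\sigma_kP^{\mathsf T}}\dd\mu_k=\int\varphi\,\dpr{\nabla(P'^{\mathsf T}\psi\circ P),\sigma_k}\dd\mu_k .
\]
After mollification this says that $\dive(\gamma_kI_m-H_k)=g_k$. Taking one more divergence and convolving with $\Phi$, we obtain
\begin{equation}\label{eq:repr}
\gamma_k=\Phi*\dive g_k+\T H_k .
\end{equation}

\emph{Step 2: The term $\T H_k$.} Let $x_R$ be the center of $R$, and write
\[
\varphi\,(A-\sigma_k)\mu_k=\beta_k+\sum_{R\in\Rc_k}\varphi(x_R)\bigl((\sigma_k)_R-\sigma_k\bigr)\mu_k\res R .
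\]
The remainder $\beta_k$ has density $\varphi(A-\sigma_k)$ with respect to $\mu_k$ outside $\bigcup\Rc_k$. On a cube $R\in\Rc_k$ its density is
\[
\varphi\,\bigl(A-(\sigma_k)_R\bigr)+\bigl(\varphi-\varphi(x_R)\bigr)\bigl((\sigma_k)_R-\sigma_k\bigr).
\]
So $|\beta_k|(\R^n)\to0$ by~\eqref{eq:small}. The term of the sum corresponding to $R$ has integral zero and total variation at most $2\mu_k(R)$. After projection and mollification it is supported in $B_R:=B(Px_R,C\ell(R))$. Thus Lemma~\ref{lem:CZ} applies, and $\T H_k\to0$ in measure and in distributions.

\emph{Step 3: Conclusion.} By~\eqref{eq:small}, both the measure of $\bigcup_RB_R$ and the integral of $\gamma_k$ over its complement tend to zero. So $\gamma_k\to0$ in measure, and by~\eqref{eq:repr} the same holds for $\Phi*\dive g_k$. Since $\nabla\Phi\in\mathrm L^s_{\rm loc}$ for $1<s<m/(m-1)$, the functions $\Phi*\dive g_k$ are bounded in $\mathrm L^s_{\rm loc}$. Hence they tend to zero in $\mathrm L^1_{\rm loc}$. Using~\eqref{eq:repr} once more, we find that $\gamma_k\to0$ in distributions. This contradicts $\int\gamma_k\dd y\ge M^{-m}$.
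\end{proof}

\subsection{Selection of the cubes}
We now show that most of the mass of $\lambda$ lies in cubes to which Lemma~\ref{lem:local} applies. Condition (a) is arranged by a random shift of the dyadic grid, a device we borrow from~\cite{NTV}.

\begin{proof}[Proof of Theorem~\ref{thm:content}]
We may assume that $|q(\tau)|\le|\tau|$, that $\alpha<1$, and that $\mu(\R^n)=1$. Choose a power of two $M\ge4n/\alpha$, and let $\eta$ be given by Lemma~\ref{lem:local}. Then fix $L$, an integer $I$, and $h>0$ such that
\[
L:=M^m/\eta,\qquad I\ge(\eta\alpha)^{-2},\qquad2^{n+m}L^{I+1}h\le\eta\alpha .
\]
We will show that
\begin{equation}\label{eq:claim}
\HH^m_\infty(S)<h\quad\text{and}\quad|{\dive\lambda}|(\R^n)<h\qquad\Longrightarrow\qquad\int q(\sigma)\dd\mu\ge-6\alpha .
\end{equation}
This suffices. Indeed, pushing $\lambda$ forward by $x\mapsto tx$ preserves $\mu(\R^n)$ and $\int q(\sigma)\dd\mu$, multiplies the content by $t^m$, and divides the mass of the divergence by $t$. So if $\HH^m_\infty(S)^{1/m}|{\dive\lambda}|(\R^n)<h^{1+1/m}$, then~\eqref{eq:claim} applies after a dilation. Otherwise we use $\int q(\sigma)\dd\mu\ge-1$. In both cases~\eqref{eq:content} holds with $6\alpha$ in place of $\alpha$ and $C=h^{-1-1/m}$.

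Assume now the hypotheses of~\eqref{eq:claim}. Fix a cover of $S$ by sets $E_l$ of diameters $d_l\in(0,1)$ with $\sum_ld_l^m<h$.

\emph{Step 1: Choice of the grid.} For $1\le i\le I$, let $r_i(x)$ be the largest $r\in2^{\mathbb Z}$ such that
\[
\mu\bigl(x+[-r,r]^n\bigr)>L^ir^m,
\]
and let $r_i(x):=0$ if there is none. The function $r_i$ is Borel, and $r_i<L^{-1/m}\le1/M$. If $E_l$ meets $\{r_i=0\}$, then $\mu(\overline{E_l})\le L^i(2d_l)^m$. Hence $\mu(\{r_i=0\})\le2^mL^ih\le\alpha$.

For $z\in[0,1)^n$, let $\mathcal D_z$ be the family of dyadic cubes of side length at most $1$, translated by $z$. Call $x$ \emph{$i$-good} if $r_i(x)>0$ and $x$ has distance at least $2r_i(x)$ from the boundary of the cube in $\mathcal D_z$ of side length $Mr_i(x)$ that contains it. Let $Z_i$ be the set of points that are not $i$-good. If $r_i(x)>0$, then the set of $z$ for which $x\in Z_i$ has measure at most $4n/M\le\alpha$. By Fubini's theorem we can fix $z$ such that
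\begin{equation}\label{eq:Zi}
\frac1I\sum_{i=1}^I\mu(Z_i)\le2\alpha .
\end{equation}

\emph{Step 2: Stopping cubes.} For $Q\in\mathcal D_z$ put
\[
\Theta(Q):=\ell(Q)^{-m}\max\bigl\{\mu(Q),\,M^m\mu(Q^\circ)\bigr\}.
\]
For $1\le i\le I+1$, let $\F_i$ be the family of maximal cubes in $\mathcal D_z$ with $\Theta(Q)>L^i$, and let $U_i$ be their union. The cubes in $\F_i$ are disjoint, and each cube in $\F_{i+1}$ is contained in a cube in $\F_i$.

Each $E_l$ is covered by $2^n$ cubes in $\mathcal D_z$ of side length less than $2d_l$. Any such cube that is not contained in $U_i$ has mass at most $L^i(2d_l)^m$. Therefore
\begin{equation}\label{eq:cover}
\mu(\R^n\setminus U_i)\le2^{n+m}L^ih\le\eta\alpha,\qquad1\le i\le I+1 .
\end{equation}

Let $x$ be $i$-good, let $r:=r_i(x)$, and let $Q_x\in\mathcal D_z$ be the cube of side length $Mr$ containing $x$. Then $x+[-r,r]^n\subset Q_x^\circ$, so $\Theta(Q_x)>L^i$. Thus $Q_x$ is contained in some $Q\in\F_i$. Since $\ell(Q)>r$ and $Q\subset x+[-\ell(Q),\ell(Q)]^n$, the maximality of $r$ gives
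\[
\mu(Q)\le L^i\ell(Q)^m .
\]
As $\Theta(Q)>L^i$, it follows that $M^m\mu(Q^\circ)>\mu(Q)$. Moreover, every cube in the family $\Rc(Q):=\{R\in\F_{i+1}:R\subset Q\}$ satisfies $L^{i+1}\ell(R)^m<M^m\mu(R)$, whence
\[
\sum_{R\in\Rc(Q)}\ell(R)^m\le\frac{M^m\mu(Q)}{L^{i+1}}\le\eta\,\ell(Q)^m .
\]
We have shown that every $i$-good point lies in a cube $Q\in\F_i$ for which (a) and (b) of Lemma~\ref{lem:local} hold with $\Rc=\Rc(Q)$.

\emph{Step 3: Choice of the level.} Define $\sigma^i:=\sigma_Q$ on each $Q\in\F_i$, and $\sigma^i:=\sigma$ outside $U_i$. This is the conditional expectation of $\sigma$, with respect to $\mu$, given the $\sigma$-algebra generated by $\F_i$ and the Borel subsets of $\R^n\setminus U_i$. These $\sigma$-algebras increase with $i$. So the differences $\sigma^{i+1}-\sigma^i$ are orthogonal in $\mathrm L^2(\mu)$, and the sum of their squared norms is at most $1$. By the Cauchy--Schwarz inequality,
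\[
\frac1I\sum_{i=1}^I\|\sigma^{i+1}-\sigma^i\|_{\mathrm L^1(\mu)}\le I^{-1/2}\le\eta\alpha .
\]
In view of~\eqref{eq:Zi}, we can fix $i\le I$ such that
\begin{equation}\label{eq:level}
\mu(Z_i)+\eta^{-1}\|\sigma^{i+1}-\sigma^i\|_{\mathrm L^1(\mu)}\le3\alpha .
\end{equation}

\emph{Step 4: Conclusion.} Let $\mathcal G$ be the family of those $Q\in\F_i$ that satisfy (a)--(d) with $\Rc=\Rc(Q)$. The cubes in $\F_i$ violating (c) have total mass at most $|{\dive\lambda}|(\R^n)\le\alpha$, because $\ell(Q)\le1$. Those violating (d) have total mass at most
\[
\eta^{-1}\mu(\R^n\setminus U_{i+1})+\eta^{-1}\|\sigma^{i+1}-\sigma^i\|_{\mathrm L^1(\mu)} .
\]
By Step~2, all other points outside $\bigcup\mathcal G$ belong to $Z_i$. So~\eqref{eq:cover} and~\eqref{eq:level} give $\mu(\R^n\setminus\bigcup\mathcal G)\le5\alpha$. Jensen's inequality and Lemma~\ref{lem:local} now yield
\[
\int q(\sigma)\dd\mu\ge\sum_{Q\in\mathcal G}q(\sigma_Q)\,\mu(Q)-5\alpha\ge-6\alpha,
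\]
which is~\eqref{eq:claim}.
\end{proof}

\subsection{The lower bound for stresses}

\begin{prop}\label{prop:liminf}
Let $\lambda_k\wsto\lambda$ in $\M(\overline\Omega;\Ms)$ and $N[\lambda_k]\wsto\gamma$. Assume that $\sup_k|{\dive\lambda_k}|(\R^3)<\infty$, and that $\lambda_k$ is concentrated on a Borel set $S_k$ with $\HH^2_\infty(S_k)\to0$. Then $\gamma\ge\rho^\circ[\lambda]$.
\end{prop}

\begin{proof}
Let $\rho(\xi)\le1$ and let $\varphi\in\mathrm C^1_c(\R^3)$ be nonnegative. The measures $\varphi\lambda_k$ and their divergences have bounded total variation. By Lemma~\ref{lem:qxi}, Theorem~\ref{thm:content} applies to them with $m=2$, $\K=\Ms$ and $q=q_\xi$. Letting first $k\to\infty$ and then $\alpha\downarrow0$, we get
\[
\int\varphi\dd\gamma-\int\varphi\dd\dpr{\xi,\lambda}=\lim_{k\to\infty}\int\varphi\dd q_\xi[\lambda_k]\ge0 .
\]
Thus $\gamma\ge\dpr{\xi,\lambda}$, and so $\frac{\mathrm d\gamma}{\mathrm d|\lambda|}\ge\dpr{\xi,\frac{\mathrm d\lambda}{\mathrm d|\lambda|}}$ holds $|\lambda|$-a.e. We conclude by taking the supremum over a countable dense subset of $\{\rho\le1\}$.
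\end{proof}

\begin{rem}
The proposition also applies under a minimum length scale. If $\omega$ has volume $\e$ and is a union of balls of radius $t_\e$, then a maximal disjoint family of these balls has at most $C\e/t_\e^3$ elements, and their threefold dilates cover $\omega$. So $\HH^2_\infty(\omega)\le C\e/t_\e$, which tends to zero if $t_\e\gg\e$.
\end{rem}

\section{Approximation by finite trusses}\label{sc:truss}

A \emph{finite truss} is a finite sum
\[
\lambda=\sum_lt_l\,v_l\otimes v_l\;\HH^1\res[a_l,b_l],\qquad v_l:=\frac{b_l-a_l}{|b_l-a_l|},
\]
with $t_l\in\R$ and distinct points $a_l,b_l\in\Omega$. It carries the load $-\dive\lambda=\sum_lt_lv_l(\delta_{b_l}-\delta_{a_l})$, and its \emph{weight} is $\sum_l|t_l|\,|b_l-a_l|\,Y(v_l)^{-1/2}$. For a balanced finite system of forces $g$ in $\Omega$, let $W(g)$ be the infimum of the weights of the finite trusses carrying $g$. For constant $Y$, the following duality argument is essentially due to Bouchitt\'e, Gangbo and Seppecher~\cite{BGS}.

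\begin{lem}\label{lem:truss}
The minimum in~\eqref{eq:Michell} is attained, and $W(f)=\kappa\in(0,\infty)$.
\end{lem}

\begin{proof}
Let $X\subset\Omega$ be a finite set containing four affinely independent points. A map $u\colon X\to\R^3$ with $(u(b)-u(a))\cdot(b-a)=0$ for all $a,b\in X$ is the restriction of an infinitesimal rigid motion. By linear duality, every balanced load on $X$ is carried by a truss with nodes in $X$. Hence $W$ is finite, and it is a seminorm. Since $\rho^\circ(\pm v\otimes v)\le Y(v)^{-1/2}$, we have $\kappa\le W(f)$. The direct method gives a minimizer in~\eqref{eq:Michell}, and $\kappa>0$ because $f\ne0$.

By the Hahn--Banach theorem there is a linear functional that is dominated by $W$ and equals $W(f)$ at $f$. We extend it linearly to all finite systems of forces in $\Omega$. It is then given by a map $u\colon\Omega\to\R^3$ such that $\sum_iF_i\cdot u(x_i)=W(f)$ and
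\begin{equation}\label{eq:twopoint}
|(u(b)-u(a))\cdot(b-a)|\le|b-a|^2\,Y\Bigl(\frac{b-a}{|b-a|}\Bigr)^{-1/2}\qquad\text{for all distinct }a,b\in\Omega .
\end{equation}

The map $u$ is continuous. Indeed, let $y_k\to y\in\Omega$, and apply~\eqref{eq:twopoint} with $a=y_k$ and $b=y+se_l$, where $l=1,2,3$ and $s>0$ is small. This shows first that $(u(y_k))_k$ is bounded. Comparing with~\eqref{eq:twopoint} for $a=y$, we see that every limit point $u_0$ satisfies $|(u_0-u(y))\cdot e_l|\le Cs$. Hence $u_0=u(y)$.

Assume without loss of generality that $0\in\Omega$. For $t\in(0,1)$, the map $x\mapsto u(tx)/t$ is defined near $\overline\Omega$ and satisfies~\eqref{eq:twopoint} there. So does any mollification $\tilde u$ of it at a small scale, and therefore $\rho((\nabla\tilde u)^{\rm sym})\le1$ on $\overline\Omega$. For a minimizer $\lambda$ in~\eqref{eq:Michell},
\[
\sum_iF_i\cdot\tilde u(x_i)=\int\dpr{(\nabla\tilde u)^{\rm sym},\mathrm d\lambda}\le\kappa .
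\]
Letting the mollification scale tend to zero and then $t\uparrow1$ gives $W(f)\le\kappa$.
\end{proof}

\begin{prop}\label{prop:limsup}
If $p_\e/\sqrt\e\to\infty$, then $\limsup_{\e\downarrow0}\inf_{\A_\e}\mathscr C_\e\le\kappa^2/2$.
\end{prop}

\begin{proof}
Fix $\vartheta\in(0,1)$ and a finite truss of weight $w$ carrying $f$. Subdividing overlapping bars and adding their forces does not increase the weight. So we may assume that all $t_l\ne0$ and that two bars have at most one point in common.

\emph{Step 1: The bars.} Let $K_l$ be the circular cylinder centered at the origin with axis $v_l$, height $1$, and cross-sectional area
\[
A_l:=\frac{\vartheta\,|t_l|}{w\sqrt{Y(v_l)}} .
\]
Let $\chi_l$ be the convolution of $\HH^1\res[a_l,b_l]$ with the normalized indicator function of $\sqrt\e K_l$, and put $\lambda_\e':=\sum_lt_l\,\chi_l\,v_l\otimes v_l$. We have $0\le\chi_l\le1/(\e A_l)$ and $\int\chi_l\dd x=|b_l-a_l|$. The supports of the $\chi_l$ are cylinders of total volume $\vartheta\e+O(\e^{3/2})$, and any two of them intersect in a set of volume $O(\e^{3/2})$. Consequently,
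\begin{equation}\label{eq:bars}
\e\int j^*(\lambda'_\e)\dd x\le\sum_l\frac{t_l^2\,|b_l-a_l|}{2Y(v_l)A_l}+O(\sqrt\e)=\frac{w^2}{2\vartheta}+O(\sqrt\e).
\end{equation}

\emph{Step 2: The joints.} We have
\[
f_\e+\dive\lambda'_\e=\sum_a\e^{-3/2}g_a\Bigl(\frac{\cdot-a}{\sqrt\e}\Bigr),
\]
where $a$ runs through the nodes and $g_a$ does not depend on $\e$. Each $g_a$ is a sum of constant vectors multiplied by normalized indicator functions of bounded sets that are symmetric about the origin. These vectors add up to zero, since the truss carries $f$. So $g_a$ is orthogonal to all affine maps.

Let $B$ be a ball around the origin containing the supports of all $g_a$. By Korn's inequality and the Lax--Milgram lemma, there is $G_a\in\mathrm L^2(\R^3;\Ms)$ that vanishes outside $B$ and satisfies $-\dive G_a=g_a$ in $\R^3$. Then
\[
\lambda_\e:=\lambda'_\e+\sum_a\e^{-1}G_a\Bigl(\frac{\cdot-a}{\sqrt\e}\Bigr)
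\]
satisfies $-\dive\lambda_\e=f_\e$ and $\e\|\lambda_\e-\lambda'_\e\|_{\mathrm L^2}^2=O(\sqrt\e)$.

\emph{Step 3: The shape.} The field $\lambda_\e$ vanishes outside the union of the cylinders from Step~1 and the balls $a+\sqrt\e B$. For small $\e$ this union has volume less than $\e$. We add to it a cylinder with axis $[a_1,b_1]$, whose radius is chosen so that the resulting set $\omega_\e$ has volume exactly $\e$. This radius is $O(\sqrt\e)$, so $\operatorname{Per}(\omega_\e;\R^3)=O(\sqrt\e)$, and $\omega_\e\in\A_\e$ for small $\e$. By~\eqref{eq:bars} and Step~2,
\[
\limsup_{\e\downarrow0}\mathscr C_\e(\omega_\e)\le\frac{w^2}{2\vartheta}.
\]
We let $\vartheta\uparrow1$ and apply Lemma~\ref{lem:truss}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:MS}]
From~\eqref{eq:B} we read off that
\begin{equation}\label{eq:Bprop}
\tr B_\Psi(T)=m\Psi(T)>0,\qquad B_\Psi(T)=B_\Psi(T)\,T .
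\end{equation}

\emph{Step 1: Sufficiency in \textup{(i)}.} Let $\K_0$ be the convex hull of $B_\Psi(G(n,m))$. It is compact, and the trace is positive on it. So $\K:=[0,\infty)\K_0$ is a closed convex cone on which $\tr\tau\ge c_0|\tau|$ for some $c_0>0$. Condition (AC1) says that $\K\cap\Lambda_m=\{0\}$. Hence every linear function is an admissible choice of $q$ in Theorem~\ref{thm:content}, and we take $q:=-\tr$.

Given $V$ as in (i), define
\[
\lambda(E):=\int_{E\times G(n,m)}B_\Psi(T)\dd V(x,T),\qquad E\subset\R^n\text{ Borel}.
\]
Then $\dive\lambda=-\delta_\Psi V$, and the density of $\lambda$ with respect to $\|V\|$ takes values in $\K_0$. In particular $|\lambda|\ge c\|V\|$. Theorem~\ref{thm:content} with $\alpha=c_0/2$ gives
\[
c_0|\lambda|(\R^n)\le\tr\lambda(\R^n)\le\frac{c_0}2|\lambda|(\R^n)+C\,\HH^m_\infty(S)^{1/m}|\delta_\Psi V|(\R^n),
\]
and~\eqref{eq:MS1} follows.

\emph{Step 2: Necessity in \textup{(i)}.} Suppose that $A=\int B_\Psi\dd\pi$ has rank $d<m$. By~\eqref{eq:Bprop}, $d\ge1$. Let $S:=(\ker A)^\perp$, let $\phi\in\mathrm C_c^1(\R^n)$ be nonnegative with $\phi(0)>0$, and let $V:=(\phi\,\HH^d\res S)\otimes\pi$. The rows of $A$ are tangent to $S$, so $\delta_\Psi V=-A\nabla\phi\;\HH^d\res S$ is a finite measure. Since $\HH^m_\infty(S)=0$ and $V\neq0$, inequality~\eqref{eq:MS1} fails.

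\emph{Step 3: Proof of \textup{(ii)}.} We use Maz'ya's truncation argument. Write $\|V\|=\theta\,\HH^m\res\Sigma$ with $\Sigma$ Borel and $\theta\ge1$, and put $p:=m/(m-1)$. Fix a smooth $\zeta\colon\R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $k\in\mathbb Z$ set $\psi_k:=\zeta(2^{-k}\phi)$ and
\[
s_k:=\|V\|(\{\phi>2^k\}),\qquad d_k:=2^{-k}\int_{\{2^k<\phi<2^{k+1}\}}|T\nabla\phi|\dd V+|\delta_\Psi V|(\{\phi>2^k\}).
\]
The varifold $\psi_kV$ has mass at least $s_{k+1}$. It is concentrated over $\Sigma\cap\{\phi>2^k\}$, a set of content at most $Cs_k$. By the product rule and~\eqref{eq:Bprop}, $|\delta_\Psi(\psi_kV)|(\R^n)\le Cd_k$. So~\eqref{eq:MS1} gives $s_{k+1}\le Cs_k^{1/m}d_k$. Since $1/m+1/p=1$, this can be written as
\[
2^{k+1}s_{k+1}^{1/p}\le C\bigl(2^ks_k^{1/p}\bigr)^{1/m}\bigl(2^kd_k\bigr)^{1/p}.
\]
The sum $J:=\sum_k2^ks_k^{1/p}$ is finite, because $\phi$ is bounded and has compact support. H\"older's inequality yields $J\le CJ^{1/m}(\sum_k2^kd_k)^{1/p}$, and hence
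\[
J\le C\sum_k2^kd_k\le C\int|T\nabla\phi|\dd V+C\int\phi\dd|\delta_\Psi V| .
\]
Finally, $\phi\le\sum_k2^k\mathbf 1_{\{\phi>2^k\}}$, so $\|\phi\|_{\mathrm L^p(\|V\|)}\le J$. This proves~\eqref{eq:MS2}.

\emph{Step 4: Proof of \textup{(iii)}.} Let $\mu:=\|V\|$. Along a subsequence $|\delta_\Psi V_k|\wsto\nu$, and $\delta_\Psi V$ is a Radon measure. Passing to the limit in~\eqref{eq:MS2}, we obtain
\[
\|\phi\|_{\mathrm L^p(\mu)}\le C\int|\nabla\phi|\dd\mu+C\int\phi\dd\nu .
\]
By the Besicovitch differentiation theorem, for $\mu$-a.e.\ $x$ the ratios $\nu(B(x,r))/\mu(B(x,r))$ and $r^n/\mu(B(x,r))$ stay bounded as $r\downarrow0$. Fix such a point and put $D(r):=r^{-m}\mu(B(x,r))$. Taking for $\phi$ a cutoff function between $B(x,r/2)$ and $B(x,r)$, we find $r_x>0$ and $C_1=C_1(n,m,\Psi)$ such that
\[
D(r/2)\le C_1D(r)^p\qquad\text{for }r<r_x .
\]
Put $c_1:=C_1^{-1/(p-1)}$. If $D(r)\le c_1/2$ for some $r<r_x$, then by induction $D(2^{-i}r)\le c_12^{-p^i}$ for all $i\geq0$. This contradicts the boundedness of $r^n/\mu(B(x,r))$. Thus $\liminf_{r\downarrow0}D(r)\ge c_1/2$ for $\mu$-a.e.\ $x$.

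The main theorem of~\cite{DDG} states that if $\Psi$ satisfies the atomic condition and $\delta_\Psi V$ is a Radon measure, then the restriction of $V$ to the points of positive lower $m$-density is rectifiable. Hence $V$ is rectifiable, and the density bound gives the bound on its multiplicity.
\end{proof}

\begin{rem}\label{rem:examples}
For $\Psi\equiv1$ we have $B_\Psi(T)=T$. Then $\int B_\Psi\dd\pi$ has trace $m$ and eigenvalues in $[0,1]$, so (AC1) holds. By compactness of $\K_0$, condition (AC1) is stable under $\mathrm C^1$-small perturbations of $\Psi$.

Now let $m=n-1$ and $\Psi(\nu^\perp)=F(\nu)$ for $|\nu|=1$, where $F$ is a norm of class $\mathrm C^1$ away from the origin. Then $B_\Psi(\nu^\perp)=F(\nu)I_n-\nu\otimes\nabla F(\nu)$. For $v\ne0$,
\[
\nabla F(v)\cdot B_\Psi(\nu^\perp)v=F(\nu)F(v)-(\nabla F(v)\cdot\nu)(\nabla F(\nu)\cdot v)\ge0,
\]
with strict inequality if $v\perp\nabla F(\nu)$. So if $\nu^\perp$ lies in the support of $\pi$, the kernel of $\int B_\Psi\dd\pi$ meets the hyperplane $\nabla F(\nu)^\perp$ only in $0$. Thus (AC1) holds, and strict convexity is not needed.
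\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:Michell}]
\emph{Step 1: Minimum values.} Let $\e_k\downarrow0$ and $\omega_k\in\A_{\e_k}$ be such that $\mathscr C_{\e_k}(\omega_k)$ has a finite limit $E$. Choose competitors $\lambda_k$ in the definition of $\mathscr C_{\e_k}(\omega_k)$ with $\e_k\int j^*(\lambda_k)\dd x\to E$. By the Cauchy--Schwarz inequality,
\[
\Bigl(\int N(\lambda_k)\dd x\Bigr)^2\le\e_k\int N(\lambda_k)^2\dd x\to2E .
\]
So along a subsequence $\lambda_k\wsto\lambda$ and $N(\lambda_k)\wsto\gamma$ as measures on $\overline\Omega$, and $-\dive\lambda=f$. The loads $f_{\e_k}$ are bounded in $\mathrm L^1$. Moreover, $\lambda_k$ is concentrated on $\omega_k^{(1)}$, and $\HH^2_\infty(\omega_k^{(1)})\le Cp_{\e_k}\to0$ by Lemma~\ref{lem:boxing}. Proposition~\ref{prop:liminf} gives $\gamma\ge\rho^\circ[\lambda]$, and hence
\begin{equation}\label{eq:chain}
\sqrt{2E}\ge\gamma(\overline\Omega)\ge\rho^\circ[\lambda](\overline\Omega)\ge\kappa .
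\end{equation}
Together with Proposition~\ref{prop:limsup}, this proves (i).

\emph{Step 2: Almost-minimizers.} If $E=\kappa^2/2$, then equality holds throughout~\eqref{eq:chain}. So $\lambda$ solves~\eqref{eq:Michell} and $\gamma=\rho^\circ[\lambda]$. Furthermore,
\[
\Bigl(\int_{\omega_k}\Bigl|N(\lambda_k)-\frac\kappa{\e_k}\Bigr|\dd x\Bigr)^2\le\e_k\int N(\lambda_k)^2\dd x-2\kappa\int N(\lambda_k)\dd x+\kappa^2\to0 .
\]
Therefore $\kappa\,\e_k^{-1}\LL^3\res\omega_k\wsto\rho^\circ[\lambda]$, which is (ii).
\end{proof}

\end{document}
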